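\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bdy}{\partial}
\renewcommand{\setminus}{\smallsetminus}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem*{claim}{Claim}

\begin{document}

\title{The reducibility problem for trisections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that no algorithm decides whether a trisection of a
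four-manifold is reducible, even when the genus is fixed.  The same
holds for being stabilized and for being standard.  In particular it is
undecidable whether three handlebodies with common boundary share a
meridian, although the distance between their disk sets can be computed
up to bounded error.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the problem of finding a curve that bounds a disk in
each of several given handlebodies.  For two handlebodies this is the
reducibility problem for Heegaard splittings.  Masur and
Schleimer~\cite{MS} emphasize its connection with the Poincar\'e
conjecture, and they solve a coarse version of it.  Three handlebodies
appear one dimension higher: Gay and Kirby~\cite{GK} show that every
smooth, closed, connected, oriented four-manifold is described by a
\emph{trisection}, which is a triple of handlebodies any two of which
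form a connected sum of copies of $S^1 \times S^2$.  A trisection is
\emph{reducible} if its three handlebodies share a meridian.  We prove
that irreducible trisections cannot be told apart, algorithmically, even
from the standard ones.

\begin{theorem}
\label{Thm:Main}
For every sufficiently large even $g$ there is a finitely presented
group $K$, with unsolvable word problem, and an algorithm converting a
word $w$ in the generators of $K$ into a diagram of a
$(g;2,2,2)$--trisection $T_w$, so that:
\begin{itemize}
\item
If $w = 1$ in $K$ then $T_w$ is standard and stabilized, and its
four-manifold is simply connected.
\item
If $w \neq 1$ in $K$ then $T_w$ is irreducible, and no trisection of
smaller genus has the same fundamental group.
\end{itemize}
\end{theorem}

Here \emph{standard} means a connected sum of trisections of genus at
most two.  The other terms are defined in Section~\ref{Sec:Trisections}.

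\subsection*{Topological application}

Waldhausen~\cite{Waldhausen} showed that a Heegaard splitting of the
three-sphere can be cut along reducing curves into pieces of genus one.
Whether trisections can be simplified in the same way is a basic
question of the theory.  It is tied to the smooth Poincar\'e conjecture
and to the generalized Property~R conjecture; see~\cite{AGK, MSZ}.  The
first step of such a simplification cannot be carried out by an
algorithm.

\begin{theorem}
\label{Thm:Undecidable}
Fix a sufficiently large even $g$.  No algorithm decides, given a
trisection diagram of genus $g$, whether the trisection is reducible.
The same holds with ``stabilized'' or ``standard'' in place of
``reducible''.
\end{theorem}

The difficulty is present among the diagrams of a single trisection.

\begin{corollary}
\label{Cor:NoBound}
For each such $g$ there is a standard trisection $T$ of genus $g$, of a
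simply connected four-manifold, with the following property.  The least
weight of a reducing curve in a diagram for $T$ is not bounded by any
computable function of the size of the diagram.
\end{corollary}

For comparison, Colding, Gabai and Ketover~\cite{CGK} decide
reducibility for Heegaard splittings of closed non-Haken hyperbolic
three-manifolds.  Our methods do not reach the general problem for two
handlebodies, which is the one raised in~\cite{MS}.  Nor do they settle
the problem for trisections of the four-sphere, since our irreducible
examples have infinite fundamental group.

\subsection*{Geometric application}

Let $\calD(V)$ be the disk set of a handlebody $V$, inside the curve
complex $\calC(S)$ of its boundary.  The distance of
Hempel~\cite{Hempel} extends to any triple $T = (S; V_1, V_2, V_3)$ of
handlebodies:
\[
d(T) = \min \big\{ \operatorname{diam}_{\calC(S)} \{D_1, D_2, D_3\}
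  \mid D_i \in \calD(V_i) \big\}.
\]
The algorithm of Masur and Schleimer extends as well.  For triples its
additive error cannot be removed.

\begin{theorem}
\label{Thm:Distance}
In each genus $g \geq 2$ there is an algorithm computing $d(T)$ up to an
error depending only on $g$.  If $g$ is even and sufficiently large then
no algorithm computes $d(T)$ exactly.
\end{theorem}

Undecidability for four-manifolds goes back to Markov~\cite{Markov}.
The closest recent work is that of Dunfield, Kegel, Li and
Ren~\cite{DKLR} on uncomputable trisection invariants of four-manifolds.
Reducibility, however, is a property of the trisection and not of the
manifold.  Markov's method simplifies a manifold by diffeomorphisms.  A
diffeomorphism relates two trisections only after
stabilization~\cite{GK}, and a stabilized trisection of genus at least
two is always reducible.  So we must make the simplification without
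ever raising the genus.

Our tool is a surgery that kills one element of the fundamental group
and raises the genus by two.  Diagrams of this kind appear in the work
of Aranda and Moeller~\cite{AM} and of Aranda and Zupan~\cite{AZ}; we
give a self-contained account in Section~\ref{Sec:Surgery}.  The surgery
is specified by three arcs in the central surface, and each new
handlebody depends on how its arc is embedded.  Nonetheless we prove, in
Theorem~\ref{Thm:Invariance}, that up to framing the new
\emph{trisection} depends only on the conjugacy class being killed.
This is the main step.  It allows us to follow Andrews--Curtis moves on
a presentation by homeomorphisms of a fixed surface
(Section~\ref{Sec:Presentations}).

Irreducibility comes from a sharp lower bound on genus
(Section~\ref{Sec:LowerBound}).  This combines the inequality of Chu and
Tillmann~\cite{CT} with a cup product estimate of the kind used
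in~\cite{HW, Kotschick}.  The groups (Section~\ref{Sec:Groups}) are
obtained by applying the Adian--Rabin construction, in the form Miller
gives following Gordon~\cite{Miller}, to the aspherical presentations of
Collins and Miller~\cite{CM}.  It is important that these groups have two
generators.  Their rank is then known exactly whenever they are
non-trivial.

\section{Background on trisections}
\label{Sec:Trisections}

\subsection{Fillings and triples}

Let $S$ be a closed, connected, oriented surface of genus $g$.  A
\emph{filling} of $S$ is a handlebody $V$ with $\bdy V = S$, taken up to
homeomorphisms that are the identity on $S$.  A \emph{meridian} is an
essential simple closed curve in $S$ bounding a disk in $V$.  A
\emph{cut system} is a collection of $g$ disjoint simple closed curves
with connected complement.  There is exactly one filling for which they
are all meridians.  Homeomorphisms of $S$ act on fillings through their
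action on cut systems.

A \emph{triple} $T = (S; V_1, V_2, V_3)$ consists of three fillings of
$S$.  Subscripts are read modulo three.  We write $T \cong T'$ if there
is an orientation-preserving homeomorphism of surfaces taking each $V_i$
to $V_i'$.  Let $N_i$ be the kernel of $\pi_1(S) \to \pi_1(V_i)$.  The
\emph{group} of the triple is
\[
\pi(T) = \pi_1(S) / N_1 N_2 N_3.
\]

A \emph{diagram} for $T$ is a triangulation of $S$ together with a cut
system for each $V_i$, lying in the one-skeleton.  Its \emph{size} is
the number of triangles.  The \emph{weight} of a normal curve is the
number of times it crosses the one-skeleton.

\begin{definition}
A triple is a \emph{$(g; k_1, k_2, k_3)$--trisection} if, for each $i$,
the three-manifold $V_{i+1} \cup_S V_{i+2}$ is a connected sum of $k_i$
copies of $S^1 \times S^2$.
\end{definition}

Note that $\pi(T)$ is then a quotient of the free group of rank $k_i$,
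for each $i$.  We use the following facts from~\cite{GK}; see
also~\cite{AGK, MSZ}.

\begin{theorem}
\label{Thm:GK}
A $(g; k_1, k_2, k_3)$--trisection $T$ determines a smooth, closed,
connected, oriented four-manifold $X$ with $\pi_1(X) \cong \pi(T)$ and
$\chi(X) = 2 + g - k_1 - k_2 - k_3$. \qed
\end{theorem}

\subsection{Connected sums}

The connected sum $T' \# T''$ is formed by taking the connected sum of
the surfaces and the boundary connected sums of the fillings.  Its group
is $\pi(T') * \pi(T'')$.  If the sum is a trisection then so are both
summands, by the uniqueness of prime decomposition for three-manifolds.

A \emph{reducing curve} for $T$ is a common meridian of $V_1$, $V_2$ and
$V_3$.  If there is one then $T$ is \emph{reducible}.  Suppose that
$g \geq 2$ and that $\delta$ is a non-separating reducing curve.  Choose
a curve crossing $\delta$ once.  The boundary of a regular neighborhood
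of the two curves is a separating reducing curve.  So, for $g \geq 2$, a
triple is reducible if and only if it is a connected sum of two triples
of positive genus.

A trisection is \emph{stabilized} if it has a summand of genus one in
which two of the meridians agree and the third crosses them once.  It is
\emph{standard} if it is a connected sum of trisections of genus at most
two.  Trisections of genus at most two are classified in~\cite{GK, MSZ,
MZ}.  We need only the following consequence, and only for
Corollary~\ref{Cor:NoBound}.

\begin{theorem}
\label{Thm:Finite}
Up to homeomorphism there are finitely many standard trisections of each
genus. \qed
\end{theorem}

\section{Background on twists and braids}
\label{Sec:Braids}

We write $\tau_\gamma$ for the right Dehn twist about a curve $\gamma$.

\begin{lemma}
\label{Lem:Pants}
Suppose that $U$ is a filling.  Suppose that $\gamma$, $\gamma'$ and
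$\delta$ are the boundary components of a pair of pants embedded in
$\bdy U$.  If $\delta$ bounds a disk in $U$ then $\tau_\delta$ and
$\tau_\gamma \tau_{\gamma'}^{-1}$ preserve $U$.
\end{lemma}

\begin{proof}
The first map extends to the twist about the disk.  The union of the
pants and the disk can be pushed to a properly embedded annulus with
boundary $\gamma \cup \gamma'$.  The second map extends to the twist
about this annulus.
\end{proof}

Suppose now that $S$ has genus at least two.  Mark three points
$p_1, p_2, p_3 \in S$.  The \emph{pure braid group} $\calB$ is the group
of mapping classes of $(S; p_1, p_2, p_3)$, fixing each point, that
become trivial when all three points are forgotten.  We recall the
standard consequences of the Birman exact sequence~\cite{Birman, FM}.

A braid $h \in \calB$ is the end of an isotopy that starts at the
identity.  The point $p_i$ traces out a loop, and its class
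$\gamma_i \in \pi_1(S, p_i)$ is the \emph{track} of $p_i$.  With the
appropriate convention for the order of multiplication, taking tracks is
a homomorphism from $\calB$ onto the product of the three fundamental
groups.  If $a$ is a path from $p_i$ to $p_j$ then, relative to
endpoints in $S$,
\begin{equation}
\label{Eqn:Track}
h(a) \simeq \gamma_i^{-1} \, a \, \gamma_j.
\end{equation}

Let $\calK_i$ be the normal subgroup of braids that become trivial when
$p_i$ alone is forgotten.  It consists of the \emph{pushes} of $p_i$
along loops in $S \setminus \{p_{i+1}, p_{i+2}\}$, and it is generated by
the pushes along simple loops.  The push along a simple loop $\gamma$ is
$\tau_{\gamma'} \tau_{\gamma''}^{-1}$, where $\gamma'$ and $\gamma''$
are the boundary components of a regular neighborhood of $\gamma$.

\begin{lemma}
\label{Lem:Factor}
Suppose that the tracks of $p_2$ and $p_3$ under $h \in \calB$ are
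trivial.  Then $h = h' h''$ with $h' \in \calK_2 \cap \calK_3$ and
$h'' \in \calK_1$.
\end{lemma}

\begin{proof}
Forget $p_1$.  Since the track of $p_2$ is trivial, $h$ becomes the push
of $p_3$ along a loop $\gamma \subset S \setminus \{p_2\}$.  Since the
track of $p_3$ is trivial, $\gamma$ is null-homotopic in $S$.  So we may
take $\gamma$ to be a product of conjugates of a small loop about $p_2$
and of its inverse.  Choose the conjugating paths to avoid $p_1$.

Let $h' \in \calK_3$ be the push of $p_3$ along this loop.  The loop is
null-homotopic in $S \setminus \{p_1\}$, so $h'$ also lies in $\calK_2$.
Finally, $h$ and $h'$ agree once $p_1$ is forgotten.
\end{proof}

\section{Surgery on triangles}
\label{Sec:Surgery}

Fix a triple $T = (S; V_1, V_2, V_3)$, of any genus $g \geq 0$.

\subsection{The construction}

Fix an oriented pair of pants $Q$ with boundary components
$m_1, m_2, m_3$.  Fix disjoint arcs $b_1, b_2, b_3 \subset Q$, with
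$b_i$ joining $m_{i+1}$ to $m_{i+2}$.

Choose disjoint disks $B_1, B_2, B_3 \subset S$, with centers $p_i$.
Let $S^\circ$ be the complement of their interiors.  Glue $Q$ to
$S^\circ$, identifying $m_i$ with $\bdy B_i$, to obtain an oriented
surface $S^+$ of genus $g + 2$.  Any two choices of disks and gluings
differ by an isotopy of $S$.

\begin{definition}
An \emph{$i$--arc} is a properly embedded arc $a_i \subset S^\circ$ with
$\bdy a_i = \bdy b_i$.  A \emph{triangle} $a = (a_1, a_2, a_3)$ is a
choice of disks and gluings as above, together with an $i$--arc for each
$i$.  The three arcs are allowed to cross one another.
\end{definition}

Adding two radii turns $a_i$ into a path in $S$ from $p_{i+1}$ to
$p_{i+2}$, which we also call $a_i$.  The \emph{loop} of the triangle is
$\ell(a) = a_1 a_2 a_3 \in \pi_1(S, p_2)$.

Let $c_i = a_i \cup b_i$.  This is a simple closed curve in $S^+$.  It
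misses $m_i$ and it crosses each of $m_{i+1}$ and $m_{i+2}$ once.  Let
$\Delta_i \subset S$ be a thin regular neighborhood of
$B_{i+1} \cup a_i \cup B_{i+2}$.  So $\Delta_i$ and $B_i$ are disjoint
disks in $S$.  Choose a cut system $\DD_i$ for $V_i$ that misses both.

The surface $Y_i = Q \cup (\Delta_i \cap S^\circ)$ is a torus with two
holes, bounded by $m_i$ and $\bdy \Delta_i$.  The curve $c_i$ does not
separate $Y_i$.  Thus
\[
\DD_i \cup \{ m_i, c_i \}
\]
is a cut system in $S^+$.  Let $V_i(a_i)$ be the filling it determines.

\begin{lemma}
\label{Lem:Survive}
Suppose that $\delta \subset S \setminus (\Delta_i \cup B_i)$ is a
simple closed curve bounding a disk in $V_i$.  Then $\delta$ bounds a
disk in $V_i(a_i)$.  In particular $V_i(a_i)$ does not depend on the
choice of $\DD_i$.
\end{lemma}

\begin{proof}
Cutting $Y_i$ along $c_i$ gives a planar surface, and all of its
boundary components other than $\bdy \Delta_i$ bound disks in
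$V_i(a_i)$.  So $\bdy \Delta_i$ does as well.  In the fundamental group
of $S \setminus (\Delta_i \cup B_i)$, the curve $\delta$ lies in the
normal closure of $\DD_i$, $m_i$ and $\bdy \Delta_i$.  Now apply Dehn's
lemma.
\end{proof}

\begin{definition}
The \emph{surgery} of $T$ along $a$ is the triple
\[
T(a) = \big( S^+; V_1(a_1), V_2(a_2), V_3(a_3) \big).
\]
\end{definition}

Suppose that $T = T' \# T''$ and that the triangle $a$ lies in the
second summand.  Choosing the cut systems to respect the sum, we find
\begin{equation}
\label{Eqn:Sum}
T(a) = T' \# T''(a).
\end{equation}

\subsection{The effect of surgery}

\begin{lemma}
\label{Lem:Pairs}
If $T$ is a $(g; k_1, k_2, k_3)$--trisection then $T(a)$ is a
$(g + 2; k_1, k_2, k_3)$--trisection.
\end{lemma}

\begin{proof}
By symmetry it is enough to show that $V_1(a_1) \cup V_2(a_2)$ is
homeomorphic to $V_1 \cup V_2$.  The former has the Heegaard diagram
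\[
\big( S^+; \; \DD_1 \cup \{m_1, c_1\}, \; \DD_2 \cup \{m_2, c_2\} \big).
\]
The curve $m_1$ meets the second cut system in a single point, which
lies on $c_2$.  So the corresponding handles cancel: we may compress the
surface along $m_1$ and erase $m_1$ and $c_2$.  Next, $m_2$ meets
$\DD_1 \cup \{c_1\}$ in a single point, which lies on $c_1$.  So we may
compress along $m_2$ and erase $m_2$ and $c_1$.  The surface is now
$S^\circ$ with three disks attached, and the diagram is
$(S; \DD_1, \DD_2)$.
\end{proof}

\begin{lemma}
\label{Lem:Group}
The group $\pi(T(a))$ is the quotient of $\pi(T)$ by the normal closure
of $\ell(a)$.  The quotient map sends the class of any loop in $S^\circ$
to the class of the same loop.
\end{lemma}

\begin{proof}
Attach the disks $B_i$ to $S^+$ along the curves $m_i$.  The result is
the union of $S$ and a two-sphere, meeting in three disks.  It has the
same fundamental group as the union of $S$ with the cone on
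$\{p_1, p_2, p_3\}$.  Let $e_i$ be the edge from the cone point to
$p_i$.  Then $c_i$ becomes the loop $e_{i+1} a_i e_{i+2}^{-1}$.

The fundamental group of this space is the free product of $\pi_1(S)$
with the free group on $c_1$ and $c_2$.  Killing the curves of the
$\DD_i$ replaces $\pi_1(S)$ by $\pi(T)$.  Killing $c_1$ and $c_2$
removes the free factor.  Since $c_1 c_2 c_3 = e_2 \, \ell(a) \,
e_2^{-1}$, killing $c_3$ then kills $\ell(a)$.
\end{proof}

\section{Surgery depends only on the loop}
\label{Sec:Invariance}

Let $Z$ be the group generated by the twists $\tau_{m_1}$, $\tau_{m_2}$
and $\tau_{m_3}$.  We take these to be supported in a thin collar of
$\bdy S^\circ$.  A \emph{reframing} of a triangle $a$ is any triangle of
the form $(z_1 a_1, z_2 a_2, z_3 a_3)$ with $z_i \in Z$.  Reframing does
not change $\ell(a)$.  The goal of this section is to prove:

\begin{theorem}
\label{Thm:Invariance}
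Suppose that $T$ is a triple of genus at least two.  Suppose that $a$
and $a'$ are triangles whose loops are conjugate in $\pi(T)$.  Then
$T(a) \cong T(a'')$ for some reframing $a''$ of $a'$.
\end{theorem}

After an isotopy of $a$ we may assume that the two triangles use the
same disks and gluings.  These are fixed for the rest of the section.

\subsection{The action of the braid group}

Every braid has a representative $h$ fixing the disks $B_i$ pointwise.
Restrict $h$ to $S^\circ$ and extend by the identity on $Q$.  This gives
a mapping class of $S^+$ that commutes with $Z$ and is well defined
modulo $Z$.  As $h$ is isotopic to the identity in $S$, it takes cut
systems for $V_i$ to cut systems for $V_i$.  Thus
\begin{equation}
\label{Eqn:Natural}
h \big( V_i(a_i) \big) = V_i \big( h(a_i) \big).
\end{equation}
This applies in particular when $h \in Z$.

Let $\calV_i$ be the set of $Z$--orbits of fillings of the form
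$V_i(a_i)$.  Write $[a_i] \in \calV_i$ for the orbit of $V_i(a_i)$.  By
\eqref{Eqn:Natural} the group $\calB$ acts on $\calV_i$.  Write
$a \sim a'$ if
\[
([a_1], [a_2], [a_3]) \quad \mbox{and} \quad ([a_1'], [a_2'], [a_3'])
\]
lie in the same orbit of the diagonal action.  If $a \sim a'$ then the
conclusion of Theorem~\ref{Thm:Invariance} holds, again by
\eqref{Eqn:Natural}.

\begin{lemma}
\label{Lem:Blind}
The subgroup $\calK_i$ acts trivially on $\calV_i$.
\end{lemma}

\begin{proof}
The push of $p_i$ along a simple loop is represented by
$\tau_{\gamma'} \tau_{\gamma''}^{-1}$, where $\gamma'$, $\gamma''$ and
$m_i$ bound a pair of pants in $S^\circ$.  The curve $m_i$ is a meridian
of every $V_i(a_i)$.  Apply Lemma~\ref{Lem:Pants}.
\end{proof}

So a braid in $\calK_2 \cap \calK_3$ can alter the first filling while
leaving the other two alone.  The next lemma shows that there are enough
such braids.

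\begin{lemma}
\label{Lem:OneArc}
Suppose that the triangles $a$ and $a'$ differ only in their $i$--arcs.
Suppose that the paths $a_i$ and $a_i'$ are homotopic in $V_i$, relative
to endpoints.  Then $a \sim a'$.
\end{lemma}

\begin{proof}
By symmetry take $i = 1$.  Use the path $a_1$ to identify
$\pi_1(S, p_2)$ with $\pi_1(S, p_3)$, and call this group $\Pi$.  Define
\[
\Phi = \{ (x, y) \in \Pi \times \Pi \mid x^{-1} y \in N_1 \}.
\]
Let $H < \calB$ be the stabilizer of $[a_1] \in \calV_1$.

\begin{claim}
Every element of $\Phi$ is the pair of tracks of $p_2$ and $p_3$ under
some braid in $H$.
\end{claim}

As in Mihailova's construction~\cite{Mihailova}, the group $\Phi$ is
generated by the diagonal together with the pairs $(1, \gamma)$, where
$\gamma$ runs over any set of normal generators for $N_1$.  It suffices
to realize these generators.

Drag the disk $\Delta_1$ around a loop $\gamma$, avoiding $B_1$, and
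return it to its starting position.  The resulting braid fixes the arc
$a_1$, so it lies in $H$.  Its tracks are $(\gamma, \gamma)$.  This
gives the diagonal.

Next take a curve of $\DD_1$.  Push a finger of it to $p_3$, to obtain a
simple loop $\gamma$ that misses $B_1 \cup B_2$ and meets the path $a_1$
only at $p_3$.  These loops normally generate $N_1$.  The push of $p_3$
along $\gamma$ has tracks $(1, \gamma)$.  It is represented by
$(\tau_{\gamma'} \tau_{\gamma''}^{-1})^{\pm 1}$, where $\gamma'$ and
$\gamma''$ are the boundary components of a regular neighborhood of
$\gamma \cup B_3$.  The arc $a_1$ leaves $B_3$ on one side of $\gamma$,
so it misses one of these curves, say $\gamma''$.  By
Lemma~\ref{Lem:Survive} the curve $\gamma''$ is a meridian of
$V_1(a_1)$.  Now $\gamma'$, $m_3$ and $\gamma''$ bound a pair of pants.
By Lemma~\ref{Lem:Pants} both $\tau_{\gamma''}$ and
$\tau_{\gamma'} \tau_{m_3}^{-1}$ preserve $V_1(a_1)$.  Since
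$\tau_{m_3} \in Z$, the push lies in $H$.  This proves the claim.

Any two embeddings into $S$ of the disjoint union of an arc and a point
are ambiently isotopic.  So there is a braid $h$ taking the path $a_1$
to the path $a_1'$.  It follows that $h [a_1] = [a_1']$.  By
\eqref{Eqn:Track} and our hypothesis, the tracks of $p_2$ and $p_3$
under $h$ form an element of $\Phi$.  By the claim we may multiply $h$
on the right by an element of $H$ to make both tracks trivial.  We still
have $h [a_1] = [a_1']$.

Factor $h = h' h''$ as in Lemma~\ref{Lem:Factor}.  By
Lemma~\ref{Lem:Blind} the braid $h''$ fixes $[a_1]$, while $h'$ fixes
$[a_2]$ and $[a_3]$.  Thus $h'$ takes $([a_1], [a_2], [a_3])$ to
$([a_1'], [a_2], [a_3])$.
\end{proof}

\subsection{Proving the theorem}

\begin{proof}[Proof of Theorem~\ref{Thm:Invariance}]
Paths that are homotopic in $S$ are homotopic in $V_i$.  So, by
Lemma~\ref{Lem:OneArc}, the equivalence class of a triangle depends only
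on the homotopy classes of its three paths in $S$.  Also, every homotopy
class of paths from $p_{i+1}$ to $p_{i+2}$ contains an $i$--arc: apply a
suitable push of $p_{i+2}$ to any one $i$--arc.

Suppose first that $\ell(a') = \gamma_2^{-1} \ell(a) \gamma_2$ in
$\pi_1(S, p_2)$.  Define
\[
\gamma_3 = a_1^{-1} \gamma_2 \, a_1', \qquad
\gamma_1 = a_2^{-1} \gamma_3 \, a_2'.
\]
Let $h$ be a braid with tracks $\gamma_1, \gamma_2, \gamma_3$.  By
\eqref{Eqn:Track} we have $h(a_i) \simeq a_i'$ for all three values of
$i$.  Thus $a \sim h(a) \sim a'$.  We deduce that the equivalence class
of $a$ depends only on the conjugacy class of $\ell(a)$ in $\pi_1(S)$.

Now fix $i$ and $x \in N_i$.  Since $N_i$ is normal, we can change the
loop from $\ell(a)$ to $\ell(a) x$ by replacing $a_i$ with an $i$--arc
that is homotopic to it in $V_i$.  By Lemma~\ref{Lem:OneArc} the
equivalence class is unchanged.  As $N_1 N_2 N_3$ is the kernel of
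$\pi_1(S) \to \pi(T)$, we are done.
\end{proof}

\begin{corollary}
\label{Cor:Null}
Suppose that $T$ is a trisection of genus at least two and that
$\ell(a)$ is trivial in $\pi(T)$.  Then $T(a)$ is homeomorphic to the
connected sum of $T$ with a trisection of genus two.
\end{corollary}

\begin{proof}
Regard $T$ as the connected sum of itself with the trisection of genus
zero.  Take $a'$ to be a triangle in the second summand.  Apply
Theorem~\ref{Thm:Invariance}, Equation~\eqref{Eqn:Sum} and
Lemma~\ref{Lem:Pairs}.
\end{proof}

\section{Trisections from presentations}
\label{Sec:Presentations}

\subsection{Realizations}

Let $E$ be the trisection of genus one having three equal fillings.  Fix
$n \geq 2$.  Let $E^n = (S; V, V, V)$ be the connected sum of $n$ copies
of $E$.  This is an $(n; n, n, n)$--trisection.  Its group is free on
generators $x_1, \ldots, x_n$, which we take to be longitudes of the
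summands.  Fix a presentation
\[
P = \langle x_1, \ldots, x_n \mid r_1, \ldots, r_m \rangle.
\]

\begin{definition}
A \emph{realization} of $P$ is a collection of triangles
$a^1, \ldots, a^m$ in $S$ so that:
\begin{itemize}
\item
the $3m$ disks are disjoint, and the arcs of each triangle miss the
disks of the other triangles,
\item
for each $i$ the arcs $a_i^1, \ldots, a_i^m$ are pairwise disjoint, and
\item
for each $j$ the loop $\ell(a^j)$ is conjugate to $r_j$ in $\pi(E^n)$.
\end{itemize}
\end{definition}

Realizations can be built one triangle at a time, as follows.  Suppose
that some triangles have been chosen, and that we are given three
further disks missing all of them.  Fix $i$.  The existing disks and the
existing $i$--arcs lie in a disjoint union of disks.  The complement of
this union is connected and carries $\pi_1(S)$.  So the complement
contains a new $i$--arc.  By pushing an endpoint of the new arc around
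loops in the complement we may give it any homotopy class in $S$.  Thus
the new triangle can be given any desired loop.

Given a realization, we perform all $m$ surgeries.  For each $i$ the
disks $B_i^j$ and $\Delta_i^j$ are pairwise disjoint.  So the $i$-th
filling has a cut system consisting of all of the curves $m_i^j$ and
$c_i^j$, together with any cut system for $V$ that misses these disks.
In particular \emph{the result does not depend on the order of the
surgeries}.  We call it a \emph{trisection associated to $P$}.

All of the choices above can be made algorithmically.  From
Lemmas~\ref{Lem:Pairs} and~\ref{Lem:Group} we deduce:

\begin{lemma}
\label{Lem:Build}
Any trisection associated to $P$ is an $(n + 2m; n, n, n)$--trisection
whose group is presented by $P$.  There is an algorithm that, given $P$,
produces a diagram for one of them. \qed
\end{lemma}

\subsection{Slides}

A \emph{slide} replaces a single relator $r_j$ by a word that is
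conjugate to $r_j$ in the group
$\langle x_1, \ldots, x_n \mid r_k, \; k \neq j \rangle$.  Conjugating a
relator, and multiplying one relator by another, are both slides.

\begin{proposition}
\label{Prop:Slide}
Suppose that $P'$ is obtained from $P$ by a slide.  Then every
trisection associated to $P$ is homeomorphic to a trisection associated
to $P'$.
\end{proposition}

\begin{proof}
Suppose that $r_j$ is replaced by $r_j'$.  Fix a realization of $P$.
Let $T$ be the result of surgery on all of its triangles other than
$a^j$.  So the given trisection is $T(a^j)$.  As described above, choose
a triangle $a'$ that completes the other triangles to a realization of
$P'$.  By Lemma~\ref{Lem:Group} the loops $\ell(a^j)$ and $\ell(a')$ are
conjugate in $\pi(T)$.  Theorem~\ref{Thm:Invariance} gives
$T(a^j) \cong T(a'')$, with $a''$ a reframing of $a'$.  Reframing takes
place near the disks of $a'$, so $a''$ also completes the other
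triangles to a realization of $P'$.
\end{proof}

\subsection{The trivial presentation}

Call a triangle in $E$ \emph{straight} if it is a reframing of a
triangle whose three paths form an embedded longitude.  Both generators
of $\pi(E) \cong \ZZ$ are loops of straight triangles.

\begin{lemma}
\label{Lem:Straight}
If $a$ is a straight triangle then $E(a)$ is standard and stabilized,
and its group is trivial.
\end{lemma}

\begin{proof}
Let $\mu$ be a meridian of $E$ that crosses $a_1$ once and misses $a_2$,
$a_3$ and the three disks.  By Lemma~\ref{Lem:Survive} it is a meridian
of $V_2(a_2)$ and of $V_3(a_3)$.  It crosses the meridian $c_1$ of
$V_1(a_1)$ once.  So the boundary of a regular neighborhood of
$\mu \cup c_1$ is a reducing curve.  On one side is a summand of genus
one, showing that $E(a)$ is stabilized.  The other summand has genus
two.  The group is trivial by Lemma~\ref{Lem:Group}.
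\end{proof}

\begin{proposition}
\label{Prop:Trivial}
Suppose that $P = \langle x_1, x_2 \mid x_1^{\pm 1}, x_2^{\pm 1}, r_3,
\ldots, r_m \rangle$.  Then every trisection associated to $P$ is
standard and stabilized.
\end{proposition}

\begin{proof}
Fix a realization and perform the surgeries in order.  By
Theorem~\ref{Thm:Invariance} and Equation~\eqref{Eqn:Sum}, the first
surgery gives a trisection homeomorphic to $E(a) \# E$, with $a$
straight.  The group of this trisection is infinite cyclic, and is
generated by the longitude of the second summand.

Use the homeomorphism to transport the second triangle to $E(a) \# E$.
Surgery on it gives the trivial group, so its loop is a generator.
Applying Theorem~\ref{Thm:Invariance} again, the second surgery gives a
trisection homeomorphic to $E(a) \# E(a')$, with $a'$ straight.  This is
standard and stabilized by Lemma~\ref{Lem:Straight}.

From now on the group is trivial.  By Corollary~\ref{Cor:Null} each
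remaining surgery adds a summand of genus two.
\end{proof}

\section{A lower bound on genus}
\label{Sec:LowerBound}

A presentation is \emph{aspherical} if its presentation two-complex has
contractible universal cover.  The \emph{rank} of a group is the least
size of a generating set.

\begin{proposition}
\label{Prop:Lower}
Suppose that $G$ has rank $n$ and has an aspherical presentation with
$n$ generators and $m$ relators.  Then every trisection with group $G$
has genus at least $n + 2m$.
\end{proposition}

\begin{proof}
Let $X$ be the four-manifold of a $(g; k_1, k_2, k_3)$--trisection with
group $G$.  A classifying space for $G$ is obtained from $X$ by
attaching cells of dimension at least three.  So $H^2(G; \QQ)$ injects
into $H^2(X; \QQ)$.  Since $H^4(G; \QQ) = 0$, the cup product vanishes
on the image.  The cup product pairing on $H^2(X; \QQ)$ is
non-degenerate, so the Betti numbers satisfy
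$\beta_2(X) \geq 2 \beta_2(G)$.  Thus
\[
\chi(X) \geq 2 - 2 \beta_1(G) + 2 \beta_2(G) = 2 (1 - n + m).
\]
Each $k_i$ is at least the rank of $G$.  Theorem~\ref{Thm:GK} now gives
\[
g = \chi(X) - 2 + k_1 + k_2 + k_3 \geq 2(m - n) + 3n = n + 2m. \qedhere
\]
\end{proof}

\begin{corollary}
\label{Cor:Irreducible}
Suppose in addition that $n \geq 2$ and that $G$ is not a free product
of two non-trivial groups.  Then every trisection associated to the
given presentation is irreducible.
\end{corollary}

\begin{proof}
Such a trisection has genus $n + 2m$.  Suppose it is a sum $T' \# T''$
of trisections of positive genus.  Then $G = \pi(T') * \pi(T'')$, so one
of the summands has group $G$.  This summand has genus less than
$n + 2m$, contradicting Proposition~\ref{Prop:Lower}.
\end{proof}

\section{Presentations with two generators}
\label{Sec:Groups}

We start from a theorem of Collins and Miller~\cite{CM}.

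\begin{theorem}
\label{Thm:CM}
There is a finite aspherical presentation of a group with unsolvable
word problem. \qed
\end{theorem}

Fix such a presentation $K = \langle y_1, \ldots, y_q \mid R \rangle$.
Taking a free product with $\ZZ^2$ adds one relator and preserves both
properties.  So $|R|$ may be any sufficiently large number.

\begin{proposition}
\label{Prop:Groups}
There is an algorithm converting a word $w$ in the $y_j$ into a
presentation $P_w$, with two generators and $|R| + 2$ relators, so that:
\begin{itemize}
\item
If $w = 1$ in $K$ then two slides bring $P_w$ to the form given in
Proposition~\ref{Prop:Trivial}.
\item
If $w \neq 1$ in $K$ then $P_w$ is aspherical.  Its group has rank two
and is not a free product of two non-trivial groups.
\end{itemize}
\end{proposition}

The relations below are taken from~\cite{Miller}.  We give the argument
in full because we need to control the presentation as well as the
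group.

\begin{proof}
Add to the presentation of $K$ three generators $s, t, u$ and the
relations
\begin{align}
s^{-1} \, t \, s &= u^{-1} (t^{-1} u t) \, u, \label{Eqn:R1} \\
s^{-2} (t^{-1} s t) \, s^2 &= u^{-2} (t^{-1} u t) \, u^2, \label{Eqn:R2} \\
s^{-3} \, [w, t] \, s^3 &= u^{-3} \, t \, u^3, \label{Eqn:R3} \\
s^{-3-j} (y_j t) \, s^{3+j} &= u^{-3-j} \, t \, u^{3+j}
   \qquad (1 \leq j \leq q). \label{Eqn:R4}
\end{align}
Call this presentation $\widehat{P}_w$ and call its group $G_w$.

Replace the generator $s$ by $v = u s^{-1}$, so that $s = v^{-1} u$.
After a conjugation, relation \eqref{Eqn:R1} reads
\[
u = t \, v \, t \, v^{-1} t^{-1}.
\]
The relations \eqref{Eqn:R4} express each $y_j$ in terms of $t$, $u$ and
$v$.  Use these $q + 1$ relations to eliminate $u$ and the $y_j$.  None
of these operations changes the homotopy type of the presentation
complex.  We are left with
\[
P_w = \langle t, v \mid r, \, r', \, \overline{R} \rangle.
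\]
Here $r$ and $r'$ come from \eqref{Eqn:R3} and \eqref{Eqn:R2}
respectively, each written as the left side times the inverse of the
right side.  The words of $\overline{R}$ come from those of $R$.

Suppose that $w = 1$ in $K$.  Then the word replacing $w$ is trivial
modulo $\overline{R}$.  So $r$ is conjugate to $t^{-1}$ modulo
$\overline{R}$, and a slide replaces $r$ by $t^{-1}$.  Modulo $t$ we
have $u = 1$ and $r' = s = v^{-1}$.  So a second slide replaces $r'$ by
$v^{-1}$.  This proves the first conclusion.

Suppose now that $w \neq 1$ in $K$.  Let $L = K * \langle t \rangle$ and
$A = L * \langle s \rangle$.  Let $A'$ be the free group on a second
copy of $t$ and on $u$.

\begin{claim}
The element $t$ and the left sides of \eqref{Eqn:R1}--\eqref{Eqn:R4}
freely generate a subgroup of $A$.  The element $t$ and the right sides
freely generate a subgroup of $A'$.
\end{claim}

The elements of the first list have the form $s^{-k} \lambda_k s^k$, for
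$0 \leq k \leq q + 3$.  When $k \neq 2$ the element $\lambda_k$ lies in
$L$ and has infinite order; for $k = 3$ this uses $w \neq 1$.  Also
$\lambda_2^e = t^{-1} s^e t$.  So every non-zero power of every
$\lambda_k$ has a normal form, in $L * \langle s \rangle$, that begins
and ends with a non-trivial syllable from $L$.  Consider a product of
non-zero powers of elements of the list, with consecutive indices
distinct.  Between the powers of $\lambda_k$ and $\lambda_{k'}$ stands
the non-trivial syllable $s^{k - k'}$.  So there is no cancellation and
the product is non-trivial.  The second list is treated in the same way,
inside $\langle t \rangle * \langle u \rangle$.  This proves the claim.

Thus $G_w$ is the amalgam of $A$ and $A'$ along a free group.  The
presentation complex of $\widehat{P}_w$ is homotopy equivalent to the
corresponding graph of spaces.  The vertex spaces and the edge space are
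aspherical, and the edge maps are $\pi_1$--injective.  So the total
space is aspherical~\cite{SW}.  Hence $P_w$ is aspherical.

Since $G_w$ contains $A$, it is non-trivial.  In the abelianization,
\eqref{Eqn:R3} kills $t$, then \eqref{Eqn:R1} kills $u$, and then
\eqref{Eqn:R2} kills $s$.  As $t$ and $v$ generate, $G_w$ is perfect.
So $G_w$ is not cyclic and its rank is two.  If $G_w$ were a free
product of two non-trivial groups then, by Grushko's theorem, both would
be cyclic.  This is impossible for a perfect group.
\end{proof}

\section{Undecidability}
\label{Sec:Undecidability}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
Choose the presentation of $K$ so that $g = 2|R| + 6$.  Given $w$,
construct $P_w$ as in Proposition~\ref{Prop:Groups}.  Use
Lemma~\ref{Lem:Build} to construct a diagram of a trisection $T_w$
associated to $P_w$.  This is a $(g; 2, 2, 2)$--trisection.

Suppose that $w = 1$.  By Proposition~\ref{Prop:Slide}, applied twice,
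$T_w$ is homeomorphic to a trisection associated to a presentation as in
Proposition~\ref{Prop:Trivial}.  So $T_w$ is standard and stabilized,
and its group is trivial.

Suppose that $w \neq 1$.  Then $T_w$ is irreducible by
Corollary~\ref{Cor:Irreducible}.  By Proposition~\ref{Prop:Lower} no
trisection of smaller genus has the same group.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Undecidable}]
In genus at least three, a trisection that is standard or stabilized is
reducible.  So each of the three properties holds for $T_w$ exactly when
$w = 1$.  An algorithm deciding any one of them would solve the word
problem in $K$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:NoBound}]
Suppose that each standard trisection of genus $g$ with trivial group
admits a computable bound.  By Theorem~\ref{Thm:Finite} a single
computable function $f$ serves for all of them.  Given $w$, build the
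diagram for $T_w$ and let $N$ be its size.  List the finitely many
connected normal curves of weight at most $f(N)$.  We can decide whether
such a curve is essential.  By Dehn's lemma and the solution of the word
problem in free groups, we can also decide whether it bounds a disk in
each filling.  If $w = 1$ then the list contains a reducing curve.  If
$w \neq 1$ then it does not.  This solves the word problem in $K$, a
contradiction.
\end{proof}

\section{Coarsely computing the distance of a triple}
\label{Sec:Distance}

Fix $S$ of genus $g \geq 2$.  We need two theorems of Masur and
Minsky~\cite{MM99, MM04} and one of Masur and Schleimer~\cite{MS}.

\begin{theorem}
\label{Thm:MM}
There are constants $\delta$ and $C$, depending only on $g$, so that
geodesic triangles in the one-skeleton of $\calC(S)$ are $\delta$--slim
and every disk set $\calD(V)$ is $C$--quasi-convex. \qed
\end{theorem}

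\begin{theorem}
\label{Thm:MS}
There is an algorithm that, given cut systems for fillings $V$ and $W$
of $S$, computes the distance between $\calD(V)$ and $\calD(W)$ up to an
error depending only on $g$. \qed
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{Thm:Distance}]
Let $\rho$ be the largest of the three distances between pairs of the
disk sets $\calD(V_i)$.  We show that
\[
\rho \leq d(T) \leq \rho + 6 \delta + 2C.
\]
The first statement of the theorem then follows from
Theorem~\ref{Thm:MS}.

The lower bound is immediate.  For the upper bound, choose for each $i$
a point $z_i$ lying within distance $\rho/2$ of both $\calD(V_{i+1})$
and $\calD(V_{i+2})$.  Consider a geodesic triangle with vertices
$z_1, z_2, z_3$.  Both ends of the side $[z_{i+1}, z_{i+2}]$ lie within
$\rho/2$ of $\calD(V_i)$.  Geodesic quadrilaterals are $2\delta$--slim,
so the whole side lies within $\rho/2 + 2\delta + C$ of $\calD(V_i)$.
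There is a point within $\delta$ of all three sides.  This point lies
within $\rho/2 + 3\delta + C$ of each disk set, and the upper bound
follows.

Finally, $d(T) = 0$ if and only if $T$ is reducible.  So the second
statement follows from Theorem~\ref{Thm:Undecidable}.
\end{proof}

\end{document}
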